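# The Szegő theorem for canonical systems of any size, and triangular factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the entropy of a matrix spectral measure of a canonical system equals the minimum of an explicit first-order action built from the Hamiltonian. No regularity is assumed. For $2\times2$ systems this replaces the two-sided estimate of Bessonov and Denisov by an identity. We deduce a description of the matrix Szegő class by a condition of Muckenhoupt type, with constants independent of the dimension. We also prove triangular factorization for Wiener–Hopf operators with operator-valued symbols and for operators of finite displacement rank, and we give a formula for a positive invertible operator that has no such factorization.

## 1. Introduction

Let $n\ge1$ and $J=\left(\begin{smallmatrix}0&-I_n\\ I_n&0\end{smallmatrix}\right)$. By a *Hamiltonian* we mean a locally integrable function $H$ from $[0,\infty)$ to the non-negative complex $2n\times2n$ matrices. It generates the canonical system
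$$JX'(s)=zH(s)X(s).\tag{1}$$
An analytic $n\times n$ matrix function $m$ in the upper half-plane $\mathbb C_+$ is a *Weyl function* of $H$ if the solution $\Psi$ of (1) with $\Psi(0,z)=\binom{-m(z)}{I}$ satisfies
$$\operatorname{Im}z\int_0^\infty\Psi^*H\Psi\,ds\le\operatorname{Im}m(z),\qquad z\in\mathbb C_+.$$
The measure in the Herglotz representation of $m$ is the corresponding spectral measure. In the limit point case $m$ is unique. Systems on finite intervals are included by extending $H$ by zero.

Put $d\rho=dx/\pi(1+x^2)$. The *entropy* of $m$ is
$$\mathcal K(m)=\log\det\operatorname{Im}m(i)-\int_{\mathbb R}\log\det\operatorname{Im}m(x)\,d\rho(x),$$
with $\mathcal K(m)=\infty$ if the integral diverges. Herglotz functions of finite entropy form the *Szegő class*. This is the class on which full-rank prediction theory of vector stationary processes is built [16].

Bessonov [2] asked how conditions on a spectral measure are reflected in its Hamiltonian. He showed for $n=1$ that even sampling measures of Paley–Wiener spaces produce Muckenhoupt weights. Bessonov and Denisov [4, 5] then characterized the real $2\times2$ Hamiltonians of the Szegő class. They compared $\mathcal K(m)$ with a sum of Muckenhoupt characteristics over intervals of fixed length in the metric $\sqrt{\det H}\,ds$.

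For $n>1$ we know only of the discrete theory [8] and of sufficient conditions for Krein systems with square summable coefficients, see [15]. The difficulty is that the system has $2n$ *speeds*, the moduli of the eigenvalues of $JH(s)$. They need not be comparable, so no single length scale is available.

Let $\tau(H)$ be the sum of the speeds, and let $\mathcal P=\{R>0:\ RJR=J\}$. A *path* is a locally absolutely continuous function $R\colon[0,\infty)\to\mathcal P$. With $\|\cdot\|_1$ the trace norm, define its *action* by
$$\mathcal A(H,R)=\int_0^\infty\ell\,ds,\qquad \ell=\tfrac12\bigl\|R^{-1/2}\bigl(iRJH+iHJR-R'\bigr)R^{-1/2}\bigr\|_1-\tau(H).\tag{2}$$
We will see that $\ell\ge0$. Our main result is the following.

**Theorem 1.** *For every Hamiltonian $H$,*
$$\inf_m\mathcal K(m)=\inf_R\mathcal A(H,R),$$
*where $m$ runs over the Weyl functions of $H$, $R$ runs over all paths, and $\inf\varnothing=\infty$. If $H$ has exactly one Weyl function $m$, then $\mathcal K(m)=\min_R\mathcal A(H,R)$. In particular, $m$ is in the Szegő class if and only if some path has finite action.*

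For real $2\times2$ Hamiltonians the identity reads
$$\mathcal K(m)=\min_R\int_0^\infty\Bigl(\sqrt{(\operatorname{tr}R^{-1}H)^2-\det R'}-2\sqrt{\det H}\Bigr)ds.$$
Here $\mathcal P$ is the hyperbolic plane and $-\det R'$ is the squared velocity of $R$. If $\det H=1$, then $\operatorname{tr}R^{-1}H=2\cosh\operatorname{dist}(H,R)$. It follows, for example, that composing $H$ with a $1$-Lipschitz map of the hyperbolic plane cannot increase the entropy.

Call $H$ *isotropic* if for almost every $s$ all its speeds equal one number $\lambda(s)$, that is, $(JH)^2=-\lambda^2I$. Every real $2\times2$ Hamiltonian is isotropic. If $\int_0^\infty\lambda=\infty$, let $\eta_k$ be the least number with $\int_0^{\eta_k}\lambda=k$, and put
$$G_k=\frac12\int_{\eta_k}^{\eta_{k+2}}H\,ds,\qquad\widetilde{\mathcal K}(H)=\sum_{k\ge0}\bigl(\tau(G_k)-2n\bigr).$$
All speeds of $G_k$ are at least $1$. Hence $\widetilde{\mathcal K}(H)<\infty$ is equivalent to $\sum_k(\det G_k-1)<\infty$.

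**Theorem 2.** *Let $H$ be isotropic, with $\int_0^\infty\operatorname{tr}H=\infty$. Then $H$ has a Weyl function $m$ in the Szegő class if and only if $\int_0^\infty\lambda=\infty$ and $\widetilde{\mathcal K}(H)<\infty$. In this case $m$ is the only Weyl function of $H$, and*
$$\tfrac13\mathcal K(m)\le\widetilde{\mathcal K}(H)\le C\mathcal K(m)e^{C\mathcal K(m)}$$
*with an absolute constant $C$. Every $n\times n$ function of the Szegő class is the Weyl function of such a Hamiltonian.*

Our other results concern the factorization problem of [2]. Let $\mathfrak N$ be a separable Hilbert space, let $0<a\le\infty$, and let $W$ be a positive, bounded, invertible operator on $L^2([0,a),\mathfrak N)$. A *triangular factorization* is a representation $W=A^*A$ in which $A$ is bounded, invertible, and maps each $L^2([0,r],\mathfrak N)$ onto itself.

We call $W$ a *Wiener–Hopf operator* if $\langle Wf,g\rangle$ does not change under a common shift of $f$ and $g$ that keeps their supports in $[0,a)$. Scalar Wiener–Hopf operators were factored in [2] for real symbols and in [3] without this restriction, which answered a question of Sakhnovich. For $a<\infty$ put $Vf(s)=\int_s^af$.

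**Theorem 3.** *The operator $W$ has a triangular factorization in each of the following cases:*

*(i) $W$ is a Wiener–Hopf operator, with $\dim\mathfrak N$ finite or infinite;*

*(ii) $a$ and $\dim\mathfrak N$ are finite, and $WV+V^*W$ has finite rank.*

Condition (ii) says that $W$ commutes with $V$ modulo finite rank. It therefore covers all positive invertible operators obtained from matrix Wiener–Hopf operators by sums, products and inversion.

Larson [11] proved by an indirect argument that non-factorable operators exist. The concrete example proposed in [14] was refuted in [2], and we know of no other example given by a formula. Let $\varphi$ be the distribution function of a random number in $[0,1]$ whose ternary digits are independent and equal $0,1,2$ with probabilities $\frac14,\frac12,\frac14$. Let $\mathcal If(x)=\int_x^1f(t)(t-x)^{-1/2}dt$ be the Abel operator.

**Theorem 4.** *The relation $\mathcal IBf=(\mathcal If)\circ\varphi$, $f\in C_c^\infty(0,1)$, defines a bounded invertible operator $B$ on $L^2[0,1]$. The operator $B^*B$ has no triangular factorization.*

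The use of a step-by-step sum rule together with semicontinuity comes from Killip and Simon [10], and for canonical systems from [4, 5]. Minimal entropy solutions of indeterminate problems go back to Arov and Krein [1]. Lemma 3.2 is a version of the classical exponential type formula, compare [9]. The main new step in Theorem 1 is Proposition 2.1. Theorem 3 uses Sakhnovich's operator identities [13] and the triangular representation of Volterra operators [9]. Theorem 4 combines Larson's idea of a similarity that is not absolutely continuous with a theorem of Beurling and Ahlfors [6].

## 2. Positive subspaces and the action

Put $j=iJ$ and $[X,Y]=\langle jX,Y\rangle$. In the orthonormal coordinates $(X_2\pm iX_1)/\sqrt2$, which we use from now on, $j=\operatorname{diag}(I,-I)$. System (1) becomes $X'=izjHX$, and its solutions satisfy
$$[X,X]'=-2\operatorname{Im}z\,\langle HX,X\rangle.\tag{3}$$
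The set $\mathcal P$ consists of the matrices $e^Z$ with $Z=Z^*$ and $Zj=-jZ$. Thus real powers of $P\in\mathcal P$ belong to $\mathcal P$ and preserve $[\cdot,\cdot]$, and $P\ge\pm j$.

Let $L$ be an $n$-dimensional subspace on which $[\cdot,\cdot]$ is positive definite, spanned by the columns of a matrix $\Psi$. Set
$$P_L=2\Psi(\Psi^*j\Psi)^{-1}\Psi^*-j.$$
The operator $P_Lj$ equals $I$ on $L$ and $-I$ on the $j$-orthogonal complement of $L$, which is negative. Hence $P_L\in\mathcal P$, and $P_L^{-1}=j$ on $L$. Every $P\in\mathcal P$ arises in this way, from $L=P^{1/2}(\mathbb C^n\oplus0)$. If $\Psi$ solves (1) and $P(s)$ corresponds to its range, then (3) gives
$$(\log\det\Psi^*j\Psi)'=-\operatorname{Im}z\,\operatorname{tr}\bigl((P+j)H\bigr).\tag{4}$$

**Proposition 2.1.** *Let $\Psi$ be a $2n\times n$ solution of (1) at $z=i$ with $\Psi^*j\Psi>0$ on $[0,r]$, and let $P$ be as above. For a path $R$ put*
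$$b=\log\det\Psi^*R\Psi-\log\det\Psi^*j\Psi.$$
*Then $b\ge0$, $b$ vanishes where $R=P^{-1}$, and*
$$b(0)+\int_0^r\bigl(\operatorname{tr}PH-\tau(H)\bigr)ds\le b(r)+\int_0^r\ell\,ds.\tag{5}$$
*Equality holds for a path with $R(0)=P(0)^{-1}$ whose construction does not depend on $r$.*

We begin with two facts about speeds.

**Lemma 2.2.** *(a) For a matrix $H\ge0$ we have $\tau(H)=\inf_{P\in\mathcal P}\operatorname{tr}PH$, and the infimum is attained if $H>0$. For a Hamiltonian, $\int_0^r\tau(H)=\inf_R\int_0^r\operatorname{tr}R^{-1}H$ over all paths.*

*(b) If $H\ge\pm\theta j$ with $\theta>0$, then $H>0$ and all its speeds are at least $\theta$.*

*Proof.* The matrices $jH$ and $Y=H^{1/2}jH^{1/2}$ have the same eigenvalues, so $\tau(H)=\|Y\|_1$. From $\pm Y\le H^{1/2}PH^{1/2}$ we get $\tau(H)\le\operatorname{tr}PH$. If $H>0$, the matrix $P=H^{-1/2}|Y|H^{-1/2}$ lies in $\mathcal P$ and gives equality. For singular $H$, apply this to $H+\varepsilon I$.

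Now take a dense sequence $P_k$ in $\mathcal P$. The functions $\min_{k\le N}\operatorname{tr}P_kH(s)$ decrease to $\tau(H(s))$. Each of them equals $\operatorname{tr}e^{Z(s)}H(s)$ for a measurable $Z$ with finitely many values. Mollifying $Z$ proves (a).

In (b) we have $\theta^2|[u,v]|^2\le\langle Hu,u\rangle\langle Hv,v\rangle$. So $H$ is invertible and $\|Y^{-1}\|\le1/\theta$. ∎

Given a path $R$, put
$$\widetilde H=R^{-1/2}HR^{-1/2},\qquad\widehat H=\tfrac12(\widetilde H+j\widetilde Hj),\qquad Q=\tfrac12R^{-1/2}R'R^{-1/2},\qquad D=j\widehat H-Q.$$
Since $R^{1/2}j=jR^{-1/2}$, definition (2) says that $\ell=\|D\|_1-\tau(H)$. The matrix $\widehat H\ge0$ commutes with $j$. Differentiating $RjR=j$ shows that $Q$ anticommutes with $j$. Therefore
$$jD+Dj=2\widehat H,\qquad\operatorname{tr}D=\operatorname{tr}jH,\qquad\operatorname{tr}R^{-1}H\le\|D\|_1\le\operatorname{tr}R^{-1}H+\|Q\|_1,\tag{6}$$
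where the lower bound uses $\operatorname{tr}jD=\operatorname{tr}R^{-1}H$. In particular $\ell\ge0$.

**Proof of Proposition 2.1.** The assertions on $b$ follow from $R\ge j$ and $P^{-1}\Psi=j\Psi$. Put $Y=R^{1/2}\Psi$, and let $\Pi$ be the orthogonal projection onto the range of $Y$. From $\Psi'=-jH\Psi$ we get $(\Psi^*R\Psi)'=-2Y^*DY$. Hence
$$(\log\det\Psi^*R\Psi)'=-\operatorname{tr}D-\operatorname{tr}D(2\Pi-I)\ge-\operatorname{tr}jH-\|D\|_1.\tag{7}$$
Subtracting (4) and integrating gives (5).

To obtain equality, let $\Psi_-$ be a $2n\times n$ solution at $z=i$ whose columns at $s=0$ span the $j$-orthogonal complement of the range of $\Psi(0)$. By (3), its range stays negative. Let $P_-(s)\in\mathcal P$ correspond to the $j$-orthogonal complement of that range. Then $P_-j\Psi_-=-\Psi_-$ and $P_-(0)=P(0)$.

Let $S$ be the geometric mean of $P$ and $P_-$, that is, the unique positive solution of $SP^{-1}S=P_-$. It depends smoothly on $P$ and $P_-$, see [7]. The matrix $jS^{-1}j$ solves the same equation, so $S\in\mathcal P$. Take $R=S^{-1}$. Then $R(0)=P(0)^{-1}$, and
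$$\Psi_-^*R\Psi=-\Psi_-^*jP_-R\Psi=-\Psi_-^*jSP^{-1}\Psi=-\Psi_-^*jSj\Psi=-\Psi_-^*R\Psi.$$
Thus the ranges of $Y$ and $Y_-=R^{1/2}\Psi_-$ are orthogonal complements for every $s$. Differentiating $\Psi_-^*R\Psi=0$ gives $Y_-^*DY=0$, so both ranges are invariant under $D$.

If $Dv=\mu v$, then $\mu[v,v]=\langle\widehat Hv,v\rangle\ge0$ by (6). The range of $Y$ is positive and that of $Y_-$ is negative. Hence $D\ge0$ on the first and $D\le0$ on the second, which is equality in (7). ∎

## 3. Proof of Theorem 1

### 3.1. Preliminaries on Schur functions

A *Schur function* is an analytic function $f$ on $\mathbb C_+$ whose values are $n\times n$ contractions. Put
$$\mathcal K(f)=\log\det(I-f^*f)(i)-\int\log\det(I-f^*f)\,d\rho,$$
again with the value $\infty$ if the integral diverges.

We use the following fact twice. If an analytic matrix function has positive definite real part, the logarithm of its determinant has bounded imaginary part. So the logarithm of the modulus of the determinant is the Poisson integral of its boundary values.

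For a Herglotz function $m$ set $f=(I+im)(I-im)^{-1}$. Then
$$4\operatorname{Im}m=(I-im)^*(I-f^*f)(I-im),$$
and the fact above gives $\mathcal K(f)=\mathcal K(m)$. Let $M(s,z)$ be the fundamental matrix of (1), with $M(0,z)=I$. By (3), $m$ is a Weyl function exactly when $M(s,z)\binom I{f(z)}$ has non-negative range for all $s$ and $z$. We call any Schur function with this property a Weyl function too. If it has finite entropy, it comes from some $m$, by the next lemma.

**Lemma 3.1.** *We have $\mathcal K(f)\ge0$. If $\mathcal K(f)<\infty$, then $\|f(z)\|<1$ in $\mathbb C_+$. If $f_k\to f$ locally uniformly and $\|f(i)\|<1$, then $\mathcal K(f)\le\liminf\mathcal K(f_k)$.*

*Proof.* The matrix $I-f(z)^*f(z)$ dominates the Poisson integral of its boundary values. As $\log\det$ is monotone and concave, the first two assertions follow. The functional $\int\log\det(I-f^*f)\,d\rho$ is concave, and it is upper semicontinuous in $L^2(\rho)$ by Fatou's lemma. So it is weakly upper semicontinuous. Finally, the boundary values of $f_k$ converge weakly to those of $f$. ∎

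### 3.2. Preliminaries on transfer matrices

Fix $r>0$ and write $N=M(r,\cdot)^{-1}$ in $n\times n$ blocks $N_{kl}$. The derivative of $NjN^*$ in $r$ is $2\operatorname{Im}z\,NjHjN^*$. Hence
$$N_{11}N_{11}^*\ge I+N_{12}N_{12}^*,\qquad\operatorname{Im}z\ge0.\tag{8}$$
So $\log|\det N_{11}|$ is a non-negative harmonic function, continuous up to $\mathbb R$. It equals the Poisson integral of its boundary values plus $c\operatorname{Im}z$, where $c=\lim_{y\to\infty}y^{-1}\log|\det N_{11}(iy)|$.

**Lemma 3.2.** *We have $2c=\int_0^r(\tau(H)+\operatorname{tr}jH)\,ds$.*

*Proof.* Let $\Psi$ solve (1) at $z=iy$ with $\Psi(r)=\binom I0$, so that $\Psi(0)=\binom{N_{11}}{N_{21}}$. By (4) and Lemma 2.2,
$$2\log|\det N_{11}|\ge\log\det(\Psi^*j\Psi)(0)\ge y\int_0^r(\tau(H)+\operatorname{tr}jH)\,ds.$$
For a fixed path $R$, formulas (6) and (7) applied to $yH$ give
$$2\log|\det N_{11}|\le y\int_0^r(\operatorname{tr}R^{-1}H+\operatorname{tr}jH)\,ds+C_R,$$
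with $C_R$ independent of $y$. Let $y\to\infty$ and use Lemma 2.2(a). ∎

**Lemma 3.3.** *Let $f$ and $f_r$ be Schur functions such that $M(r,z)$ maps the graph of $f(z)$ onto the graph of $f_r(z)$ for all $z\in\mathbb C_+$. If one of them has finite entropy, so does the other, and*
$$\mathcal K(f)=\mathcal K(f_r)+\int_0^r\bigl(\operatorname{tr}PH-\tau(H)\bigr)ds,\tag{9}$$
*where $P$ corresponds to $\Psi(s)=M(s,i)\binom I{f(i)}$.*

*Proof.* We have $N\binom I{f_r}=\binom IfF$, where $F=N_{11}(I+N_{11}^{-1}N_{12}f_r)$. By (8), the second factor has positive definite real part. Thus $\log|\det F|$ is $\rho$-integrable, and
$$\log|\det F(i)|=\int\log|\det F|\,d\rho+c.$$
For real $z$ the form $[\cdot,\cdot]$ is conserved, so $I-f_r^*f_r=F^*(I-f^*f)F$ almost everywhere on $\mathbb R$. This proves the first assertion.

At $z=i$ we have $I-f_r^*f_r=F^*(\Psi^*j\Psi)(r)F$. By Lemma 3.1 and (3), $\Psi^*j\Psi>0$ on $[0,r]$. Combining these relations,
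$$\mathcal K(f)-\mathcal K(f_r)=\log\det(\Psi^*j\Psi)(0)-\log\det(\Psi^*j\Psi)(r)-2c.$$
Now apply (4) and Lemma 3.2. ∎

### 3.3. Proof of Theorem 1

Let $f$ be a Weyl function of finite entropy. An $n$-dimensional non-negative subspace is the graph of a contraction, so Lemma 3.3 applies for every $r$. Take the path giving equality in Proposition 2.1. Since $b(0)=0$, $b(r)\ge0$ and $\mathcal K(f_r)\ge0$, we obtain
$$\mathcal A(H,R)\le\int_0^\infty\bigl(\operatorname{tr}PH-\tau(H)\bigr)ds\le\mathcal K(f),\qquad R(0)=P(0)^{-1}.\tag{10}$$

Conversely, let $R$ be a path of finite action. For $r>0$ choose the positive subspace $L$ with $P_L=R(r)^{-1}$. By (3), $M(r,z)^{-1}L$ is the graph of a Schur function $f^{(r)}(z)$. A constant strict contraction has entropy zero, and here $b(r)=0$. So (5) and (9) give
$$b(0)+\mathcal K(f^{(r)})\le\mathcal A(H,R).$$
Both terms on the left are non-negative. The bound on $b(0)$ keeps $\det(I-f^{(r)*}f^{(r)})(i)$ away from zero.

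Along a sequence $r\to\infty$, the functions $f^{(r)}$ therefore converge locally uniformly to a Schur function $f$ with $\|f(i)\|<1$. The range of $M(s,z)\binom I{f^{(r)}(z)}$ is positive for $s\le r$, so $f$ is a Weyl function. Lemma 3.1 gives $\mathcal K(f)\le\mathcal A(H,R)$.

Thus the two infima are equal. If the Weyl function is unique and has finite entropy, the path in (10) is a minimizer. ∎

## 4. Proof of Theorem 2

We give $\mathcal P$ the Riemannian metric $|R'|=\|R^{-1/2}R'R^{-1/2}\|_2$. Its distance is $d(R,S)=\|\log(R^{-1/2}SR^{-1/2})\|_2$, see [7]. For an isotropic matrix $H$ with speed $\lambda$, put
$$\delta(H,R)=\operatorname{tr}R^{-1}H-2n\lambda.$$
If $\lambda>0$, then $H/\lambda\in\mathcal P$. In all cases $H\ge\pm\lambda j$. The quantities $\ell$, $\delta$, $d$ are unchanged when all matrices are transformed by $X\mapsto gXg$ with a constant $g\in\mathcal P$.

For $R,S\in\mathcal P$, the eigenvalues $t_k$ of $\log(R^{-1/2}SR^{-1/2})$ are symmetric about zero, and $\delta(R,S)=\sum(\cosh t_k-1)$. Hence
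$$\tfrac12d(R,S)^2\le\delta(R,S)\le\cosh d(R,S)-1.\tag{11}$$

**Lemma 4.1.** *Let $H$ be isotropic, let $R$ be a path, and let $S\in\mathcal P$. Almost everywhere:*

*(a) $\delta(H,R)\le\ell$ and $|R'|^2\le4(2\lambda\ell+\ell^2)$;*

*(b) if $|R'|=\lambda v$, then $\ell\le\delta(H,R)+\lambda v^2/8$;*

*(c) $\delta(H,S)\le2(\alpha+\lambda\beta+\alpha\beta)$, where $\alpha=\delta(H,R)$ and $\beta=\delta(R,S)$.*

*Proof.* We may assume that $R=I$ at the point considered. Write $H=\widehat H+H_o$, where $H_o$ anticommutes with $j$. The identity $HjHj=\lambda^2I$ gives $\widehat H^2=\lambda^2I+H_o^2$. Therefore
$$\widehat H\ge\lambda I,\qquad\operatorname{tr}(\widehat H-\lambda I)=\alpha,\qquad\|H_o\|_2^2\le2\lambda\alpha+\alpha^2.$$

The first part of (a) is contained in (6). By (6), every eigenvalue of $D$ has modulus at least $\lambda$, so $\|D\|_2^2\le2n\lambda^2+2\lambda\ell+\ell^2$. Also $\|D\|_2^2=\|\widehat H\|_2^2+\|Q\|_2^2\ge2n\lambda^2+|R'|^2/4$. This proves (a).

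Assertion (b) follows from
$$\|D\|_1\le\alpha+\|\lambda j-Q\|_1=\alpha+\operatorname{tr}\sqrt{\lambda^2I+Q^2}.$$

For (c), split $S^{-1}$ in the same way as $H$. This gives
$$\delta(H,S)\le\alpha+\lambda\beta+\alpha\beta+\sqrt{\alpha(2+\beta)\cdot\beta(2\lambda+\alpha)},$$
and the square root is at most $\alpha+\lambda\beta+\alpha\beta$. ∎

By (a), $|R'|\le2(\lambda+\ell)$. Since $\operatorname{tr}H\le\|R\|\operatorname{tr}R^{-1}H$, a path of action at most $\mathcal A$ yields
$$\int_0^r\operatorname{tr}H\,ds\le\|R(0)\|\,e^{2\Lambda+2\mathcal A}(2n\Lambda+\mathcal A),\qquad\Lambda=\int_0^r\lambda\,ds.\tag{12}$$

**Lemma 4.2.** *If a Hamiltonian satisfies $H\ge\pm\theta j$, where $\theta\ge0$ and $\int_0^\infty\theta=\infty$, then it has at most one Weyl function.*

*Proof.* Suppose two Weyl functions satisfy $f(z)u\ne\tilde f(z)u$. The solution with $X(0)=(0,\,f(z)u-\tilde f(z)u)$ is a difference of two solutions with $\int\langle HX,X\rangle<\infty$. But (3) gives $[X,X](s)\le[X,X](0)<0$. So $\langle HX,X\rangle\ge\theta\,|[X,X](0)|$ is not integrable, a contradiction. ∎

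**Proof of Theorem 2.** *Necessity.* Let $m$ be a Weyl function of finite entropy, and take $R$ from (10). Estimate (12) shows that $\int_0^\infty\lambda=\infty$. By Lemma 4.2, $m$ is unique.

Put $a_k=\int_{\eta_k}^{\eta_{k+2}}\ell$, so that $\sum a_k\le2\mathcal K(m)$. By Lemma 4.1(a), the length of $R$ on $[\eta_k,\eta_{k+2}]$ is at most $4\sqrt{a_k}+2a_k$. Lemma 2.2, Lemma 4.1(c) and (11) give
$$\tau(G_k)-2n\le\frac12\int_{\eta_k}^{\eta_{k+2}}\delta(H,R(\eta_k))\,ds\le a_k+(2+a_k)\bigl(\cosh(4\sqrt{a_k}+2a_k)-1\bigr).$$
The right side is at most $Ca_ke^{Ca_k}$. Summation gives the upper estimate for $\widetilde{\mathcal K}(H)$.

*Sufficiency.* We have $G_k\ge\pm j$. Lemma 2.2 provides $R_k\in\mathcal P$ with
$$\int_{\eta_k}^{\eta_{k+2}}\delta(H,R_k)\,ds=2\bigl(\tau(G_k)-2n\bigr).$$
Let $R=R_0$ on $[0,\eta_1]$. On $[\eta_k,\eta_{k+1}]$, $k\ge1$, let $R$ follow the geodesic from $R_{k-1}$ to $R_k$ with $|R'|=\lambda d_k$, where $d_k=d(R_{k-1},R_k)$.

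Put $u=\delta(H,R_{k-1})+\delta(H,R_k)$ on this interval. Convexity of $t\mapsto\operatorname{tr}e^{-tZ}H$ gives $\delta(H,R)\le u$. Where $\lambda>0$, the triangle inequality through $H/\lambda$ and (11) give $\lambda d_k^2\le4u$. Hence $\ell\le\frac32u$ by Lemma 4.1(b), and $\mathcal A(H,R)\le3\widetilde{\mathcal K}(H)$. Theorem 1 and Lemma 4.2 complete this part.

*Existence.* Let $f$ be a Schur function of finite entropy. For $h>0$ put
$$f^h(z)=f\bigl(\tan(hz)/\tanh h\bigr).$$
The inner map in this formula fixes $i$ and has real boundary values, so it preserves $\rho$. Thus $\mathcal K(f^h)=\mathcal K(f)$ and $f^h(i)=f(i)$. Also $f^h\to f$ locally uniformly as $h\to0$.

The function $f^h$ depends analytically on $\zeta=e^{2ihz}$ in the whole unit disk, and we apply the Schur algorithm to it. Choose $g\in\mathcal P$ that maps $\mathbb C^n\oplus0$ onto its graph at $\zeta=0$. By the Schwarz lemma, $g^{-1}$ maps the graph of $f^h$ onto the graph of $\zeta F(\zeta)$, where $F$ is analytic and contractive.

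Set $H_h=g^{-2}$ on $[0,h)$. The transfer matrix $ge^{ihzj}g^{-1}$ maps the graph of $f^h$ onto the image under $g$ of the graph of $F(\zeta)$. This is again the graph of a Schur function of $\zeta$, and its entropy is finite by Lemma 3.3. Iteration gives a $\mathcal P$-valued step Hamiltonian $H_h$ with Weyl function $f^h$.

Change the variable $s$ so that $\operatorname{tr}H_h=1$, and let $\lambda_h$ be the resulting speed. Along a sequence $h\to0$ we have weak-star limits $H_h\to H$ and $\lambda_h\to\theta$. Then $\operatorname{tr}H=1$ and $H\ge\pm\theta j$. By the Arzelà–Ascoli theorem, the fundamental matrices converge locally uniformly to that of $H$. Hence $f$ is a Weyl function of $H$.

Apply (12) to $H_h$ and the path from (10). The initial point of that path does not depend on $h$, and its action is at most $\mathcal K(f)$. Passing to the limit, we find $\int_0^\infty\theta=\infty$. So $f$ is the only Weyl function of $H$.

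By Lemma 3.3, the solution defining $P$ for $H$ and $f$ has positive range at every $s$. The corresponding functions $P_h$ therefore converge to $P$ locally uniformly. Passing to the limit in (10) for $H_h$ on finite intervals, and then using Theorem 1 and (10) for $H$, we get
$$\int_0^\infty(\operatorname{tr}PH-2n\theta)\,ds\le\mathcal K(f)\le\int_0^\infty\bigl(\operatorname{tr}PH-\tau(H)\bigr)ds.$$
All speeds of $H$ are at least $\theta$, by Lemma 2.2(b). The last display forces all of them to equal $\theta$ almost everywhere. Thus $H$ is isotropic. ∎

## 5. Proof of Theorem 3

### 5.1. Preliminaries on chains of subspaces

Let $\mathfrak H$ be $L^2([0,a),\mathfrak N)$ with the inner product $(f,g)=\langle Wf,g\rangle$. In this section adjoints refer to $\mathfrak H$. Let $\mathfrak H_r$ consist of the functions supported in $[0,r]$. Let $E$ be the projection-valued measure for which $E([0,r])$ projects onto $\mathfrak H_r$. It has no atoms.

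It suffices to prove that $E$ is absolutely continuous and has multiplicity $\dim\mathfrak N$ Lebesgue almost everywhere. Indeed, the spectral theorem then gives a unitary operator $A\colon\mathfrak H\to L^2([0,a),\mathfrak N)$ mapping each $\mathfrak H_r$ onto $L^2([0,r],\mathfrak N)$. Regarded as an operator on $L^2$, it is the required factor.

This property of $E$ is local. So we may assume that $a<\infty$ and, in case (i), that $W$ is the compression of a Wiener–Hopf operator on a longer interval.

Put $\kappa=(\|W\|\|W^{-1}\|)^{1/2}$, and let $V_0f(s)=\int_s^1f$ on $L^2[0,1]$. For $\Delta=[r,r']$ identify $E(\Delta)\mathfrak H$ with $\mathfrak H_{r'}/\mathfrak H_r$. This shows that the compression $V_\Delta$ of $V$ to $E(\Delta)\mathfrak H$ is similar to $|\Delta|\,V_0\otimes I_{\mathfrak N}$, with condition number at most $\kappa$. In particular, $\|V_\Delta\|\le\kappa|\Delta|$.

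In both cases we will have
$$V+V^*=\Gamma^*\sigma\Gamma,$$
with $\Gamma$ bounded and $\sigma$ a self-adjoint involution. Put $G(S)=\Gamma E(S)\Gamma^*$. Then
$$\|G(\Delta)^{1/2}\sigma G(\Delta)^{1/2}\|=\|V_\Delta+V_\Delta^*\|\le2\kappa|\Delta|.\tag{13}$$
Since $V\mathfrak H_r\subset\mathfrak H_r$ and the diagonal blocks of $V$ are small, we also have
$$V=\lim\sum_{k<l}E(\Delta_k)\Gamma^*\sigma\Gamma E(\Delta_l)\tag{14}$$
in norm, as the mesh of the ordered partition $\{\Delta_k\}$ tends to zero.

### 5.2. Operators of finite displacement rank

In case (ii), let $n=\dim\mathfrak N$ and take $\Gamma\colon\mathfrak H\to\mathbb C^q$. Diagonalize $E$ as $\mathfrak H=\int^\oplus\mathfrak N(s)\,d\nu(s)$, where $\nu=ds+\nu_0$, the measure $\nu_0$ is singular and has no atoms, and zero fibers are allowed. Then $\Gamma f=\int\gamma f\,d\nu$ with $\gamma$ square integrable, and (14) gives
$$Vf(s)=\int_{t>s}\gamma(s)^*\sigma\gamma(t)f(t)\,d\nu(t).\tag{15}$$
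As $V$ is injective, so is $\gamma(s)$ almost everywhere. By polar decomposition we may assume that $\gamma(s)$ is a non-negative $q\times q$ matrix with range $\mathfrak N(s)$. Put $B(s)=\gamma(s)\sigma\gamma(s)$. Dividing (13) by $\nu(\Delta)$ and shrinking $\Delta$, we see that $B=0$ $\nu_0$-almost everywhere.

Let $F$ project each fiber $\mathfrak N(s)$ onto the spectral subspace where $B(s)\le0$. Then
$$\operatorname{tr}F(V+V^*)=\int\operatorname{tr}F(s)B(s)\,d\nu\le0.$$
Write $\mathcal C(X)=(I-X)(I+X)^{-1}$. For $y>0$ put $T=yV(I+yV)^{-1}$ and $U=\mathcal C(yV)=I-2T$. Since $V_0$ is accretive, $\|U\|\le\kappa$. The operator
$$4T^*T-2(T+T^*)=U^*U-I=-2y(I+yV^*)^{-1}(V+V^*)(I+yV)^{-1}$$
has rank at most $q$.

Further, $T=yV-yVT$. Both $FV$ and $T$ are Hilbert–Schmidt operators with kernels supported in $t>s$, so $\operatorname{tr}FVT=0$. Consequently
$$4\|TF\|_2^2=\operatorname{tr}F(U^*U-I)+2y\operatorname{tr}F(V+V^*)\le q\kappa^2.$$
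As $y\to\infty$, $T$ tends strongly to $I$, because $(I-T)V=T/y$ and $V$ has dense range. So $F$ has finite rank. Since $\nu$ has no atoms, $F=0$. Thus $E$ is absolutely continuous, $B(s)\ge0$, and $\dim\mathfrak N(s)=\operatorname{rank}B(s)$.

It remains to find $p=\operatorname{rank}B(s)$ at an $L^2$ Lebesgue point $s$ of $\gamma$. Let $\Delta=[s,s+h]$. Extend $h^{-1}V_\Delta$ by zero to $L^2(\Delta,\mathbb C^q)$ and rescale it to $[0,1]$. By (15), the resulting operators $X_h$ converge in norm to $X=V_0\otimes B(s)$.

The real part of $V_0$ is non-negative of rank one. So $|\mathcal C(yV_0)|$ equals a number $\varepsilon(y)\le1$ on one line and equals $I$ on its complement. From $(I-yV_0)^{-1}1=e^{y(1-t)}$ we get $\varepsilon(y)\to0$ as $y\to\infty$. Hence, for a large fixed $y$:

- $\mathcal C(yX_h)$ has norm at most $1/4$ on a subspace of dimension $n$, and is bounded below by $1/\kappa$ on a subspace of codimension $n$;
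- $\mathcal C(yX)$ has norm at most $1/(4\kappa)$ on a subspace of dimension $p$, and is isometric on a subspace of codimension $p$.

Since $\mathcal C(yX_h)\to\mathcal C(yX)$ in norm, intersecting these subspaces excludes both $n>p$ and $p>n$. This proves (ii).

### 5.3. Wiener–Hopf operators

Let $\alpha f=\int_0^af$, let $\chi_r$ be the indicator of $[0,r]$, and let $S_h$ be the right shift by $h$.

**Lemma 5.1.** *There is a bounded operator $\beta\colon\mathfrak H\to\mathfrak N$ such that*
$$(Vf,g)+(f,Vg)=\langle\beta f,\alpha g\rangle+\langle\alpha f,\beta g\rangle,\tag{16}$$
$$(\chi_re,\chi_re)=2\operatorname{Re}\langle\beta\chi_re,e\rangle,\qquad e\in\mathfrak N,\tag{17}$$
*and, for $f\in\mathfrak H_r$ and $r+h\le a$,*
$$\langle\beta S_hf,e\rangle-(S_hf,\chi_{r+h}e)=\langle\beta f,e\rangle-(f,\chi_re).\tag{18}$$

*Proof.* First consider a form $\iint\langle k(s-t)f(s),g(t)\rangle\,ds\,dt$, where $k$ is norm continuous and $k(-u)=k(u)^*$. Put $\psi(u)=\int_0^uk$ and $\beta f=\int\psi f$. The left side of (16) has kernel $\psi(s)+\psi(t)^*$. Both sides of (17) equal $2\operatorname{Re}\int_0^r\langle\psi e,e\rangle$. Both sides of (18) equal $\int\langle\psi(s-r)f(s),e\rangle\,ds$.

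The three identities survive adding $iC\alpha$ to $\beta$, with $C=C^*$. So we can make $e\mapsto\beta\chi_ae$ self-adjoint. Then (17) with $r=a$ and (16) with $g=\chi_ae$ express $\beta$ explicitly through the form, and bound its norm by a multiple of the norm of the form.

In general, apply this to the forms $(u_\varepsilon*f,u_\varepsilon*g)$ with $u_\varepsilon=\chi_\varepsilon/\varepsilon$, computed on the longer interval. They have continuous difference kernels, are uniformly bounded, and converge to $(f,g)$. The corresponding operators $\beta$ converge weakly, and the identities pass to the limit. ∎

By (16) we may take $\Gamma=\binom\alpha\beta$ and $\sigma=\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$ on $\mathfrak N\oplus\mathfrak N$. If $\dim\mathfrak N<\infty$, the theorem now follows from (ii). In infinite dimension we use one more consequence of shift invariance.

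For $v=(e,e')$ consider the functional $f\mapsto\langle\Gamma f,v\rangle-(f,\chi_re')$ on $\mathfrak H_r$. By (18) it is preserved by the isometry $S_h\colon\mathfrak H_r\to\mathfrak H_{r+h}$, so its norm does not decrease with $r$. By (17), the square of this norm is
$$\|E([0,r])\Gamma^*v-\chi_re'\|^2=\langle G([0,r])v,v\rangle-r\langle\sigma v,v\rangle.$$
Therefore, for every Borel set $S$,
$$G(S)\ge|S|\sigma.\tag{19}$$
The measure $\widehat G(S)=2G(S)-|S|\sigma$ thus satisfies $\widehat G(S)\ge\pm|S|\sigma$.

Let $v\ne0$ be of the form $(e,0)$ or $(0,e)$, and put $\omega(S)=\langle G(S)v,v\rangle$. Fix an interval $\Delta$ and set $w=\sigma G(\Delta)v$. Then $\langle\sigma v,w\rangle=\omega(\Delta)$ and $\langle\sigma v,v\rangle=0$. The Cauchy–Schwarz inequality and (13) give
$$|S|^2\omega(\Delta)^2\le2\omega(S)\langle\widehat G(S)w,w\rangle,\qquad\langle\widehat G(\Delta)w,w\rangle\le10\kappa^2|\Delta|^2\omega(\Delta).\tag{20}$$
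Take for $S$ the interval $\Delta$ with a null set carrying the singular part of $\omega$ removed. We get $\omega(\Delta)\le20\kappa^2\int_\Delta\omega'$ for all $\Delta$, so $\omega$ is absolutely continuous.

Hence the range of $\Gamma^*$ lies in the absolutely continuous subspace of $E$. By (14), $V$ vanishes on the singular subspace, which must be zero because $V$ is injective.

Finally, let $e_1,\dots,e_p$ be orthonormal in $\mathfrak N$. By (19), the Gram matrix of the vectors $E(S)\Gamma^*(e_k,e_k)$ is at least $2|S|I_p$. So the multiplicity of $E$ is at least $p$ almost everywhere, for every $p$. This completes the proof of Theorem 3. ∎

**Remark.** Differentiating the first inequality in (20) and integrating over $\Delta$ gives $\omega(\Delta)\int_\Delta(1/\omega')\le20\kappa^2|\Delta|^2$. So the Muckenhoupt property found in [2] holds for operator-valued symbols, with a constant that does not depend on $\dim\mathfrak N$.

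## 6. Appendix. An operator without triangular factorization

We prove Theorem 4. Extend $\varphi$ to $\mathbb R$ by $\varphi(x+1)=\varphi(x)+1$. It is an increasing homeomorphism, and $d\varphi$ is singular by the law of large numbers.

Two adjacent triadic intervals of equal length have $d\varphi$-masses within a factor $2$ of each other. This is clear for siblings, and otherwise the ratio equals that of the parents. It follows that any two adjacent intervals of equal length have comparable masses, that is, $\varphi$ is quasisymmetric.

Let $\mathcal D$ be the completion of the continuous compactly supported functions with finite norm $\bigl(\frac1{2\pi}\int|\xi||\widehat F(\xi)|^2d\xi\bigr)^{1/2}$. Let $\mathcal D_r$ be the closure of those supported in $(-\infty,r)$. We use the following classical theorem [6, 12]: *composition with a quasisymmetric homeomorphism of $\mathbb R$ is a bounded invertible operator on $\mathcal D$.* Thus $C_\varphi F=F\circ\varphi$ maps $\mathcal D_{\varphi(r)}$ onto $\mathcal D_r$.

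The half-derivative $\partial^{1/2}$, with Fourier multiplier $(-i\xi)^{1/2}$, is unitary from $\mathcal D$ to $L^2(\mathbb R)$. It maps $\mathcal D_r$ onto $L^2(-\infty,r)$. Indeed, the functions $F-F'$ with $F\in C_c^\infty(-\infty,r)$ are dense in $L^2(-\infty,r)$, and $(-i\xi)^{1/2}/(1-i\xi)$ is a bounded outer function in $\mathbb C_+$. On these subspaces the inverse of $\partial^{1/2}$ is $f\mapsto\pi^{-1/2}\int_x^\infty f(t)(t-x)^{-1/2}dt$.

So $\partial^{1/2}C_\varphi\partial^{-1/2}$ is bounded and invertible on $L^2(\mathbb R)$, and it maps $L^2(-\infty,\varphi(r))$ onto $L^2(-\infty,r)$. As $\varphi$ fixes $0$ and $1$, it induces an invertible operator $B$ on $L^2(-\infty,1)/L^2(-\infty,0)=L^2[0,1]$. This operator satisfies the relation in Theorem 4, and
$$BL^2[0,\varphi(r)]=L^2[0,r],\qquad0\le r\le1.$$

Suppose that $B^*B=A^*A$ is a triangular factorization. Then $U=BA^{-1}$ is unitary and maps $L^2[0,\varphi(r)]$ onto $L^2[0,r]$. It therefore intertwines the orthogonal projections onto these subspaces. Applying this to the constant function $1$ gives
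$$\varphi(r)=\int_0^r|U1|^2\,dx.$$
This contradicts the singularity of $d\varphi$. ∎

**Remark.** The chain $L^2[0,\varphi(r)]\oplus L^2[0,r]$ has multiplicity one, since $d\varphi\perp dr$. The operator $B\oplus I$ maps it onto a chain of multiplicity two. This makes Larson's solution [11] of Ringrose's problem on similarity and multiplicity explicit.
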